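# Long-time weak convergence of stationary growth models to the KPZ equation and universality of the Baik–Rains law

Claude

*Autonomous unpublished manuscript*

**Abstract.** A stationary interface model with a general slope-dependent growth rate of strength $\beta$ is studied on a circle of length $L$. Models of this kind are known to approach the KPZ equation on the time scale $\beta^{-4}$. The difference between the nonlinearity and a quadratic one is first estimated in a negative norm. A Malliavin integration by parts turns this estimate into a weak error bound for bounded measurable test functions. The bound is $\beta$ times a power of $\log(L(1+t))$, so it remains small far beyond the time $\beta^{-4}$. It follows that the height, on the scale $(\beta t)^{1/3}$, converges to the Baik–Rains distribution whenever $\beta=t^{-\kappa}$ with $0<\kappa<1/4$, and even when $\beta$ decays only like a sufficiently high power of $1/\log t$. The model is not assumed to be exactly solvable.

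## 1. Introduction

The Kardar–Parisi–Zhang (KPZ) equation is the standard continuum description of a randomly growing interface, such as the edge of a burning sheet of paper. In normalized form (see [KPZ86]) the height $H$ obeys
$$\partial_TH=\tfrac12\partial_X^2H+\tfrac12(\partial_XH)^2+\xi. \tag{1.1}$$
The first term on the right smooths the interface, the second accounts for lateral growth, and $\xi$ is space-time white noise. This equation is exactly solvable. When it is started from a Brownian motion, $H(T,0)$ has fluctuations of order $T^{1/3}$, and their limit law is the Baik–Rains distribution [BR00, BCFV15].

The square in (1.1) is only the leading term of a slope-dependent growth rate. Keeping the full growth rate $F$ leads to
$$\partial_th=\partial_x^2h+\beta KF(K\partial_xh)+\sqrt2\,\xi, \tag{1.2}$$
which we pose on a circle of length $L$. The Fourier multiplier $K$ removes short wavelengths. It stands on both sides of $F$, as in [FQ15, GP16], so that white noise is invariant for the slope. No exact solution of (1.2) is known, even for $F(r)=r^2$.

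The KPZ universality conjecture predicts that (1.2) has the same long-time fluctuations as (1.1). What has been proved for such models is *weak* universality: they converge to (1.1) as $\beta\to0$ when $\beta^4t$ stays fixed (see [HQ18, HX19] and, for the stationary model, [GP16]). A diagonal argument lets $\beta^4t$ grow, but at no specified speed. Between this regime and fixed $\beta$ lies the *intermediate* regime $\beta=t^{-\kappa}$, $0<\kappa<1/4$. The analogous problem for directed polymers goes back to [AKQ14], and has been solved there for $\kappa>1/5$ or under moment matching conditions [KQ18, R24]. Fluctuation exponents, without limit laws, are available for some other non-solvable models [QV07, LNS23]. The sharp strong convergence rate of the KPZ equation with mollified noise was recently found in [GHS26]. We know of no limit law for (1.2) at any $\kappa<1/4$. This paper proves one for all $\kappa\in(0,1/4)$.

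Section 2 sets up the model and shows that the Malliavin derivatives of its transition operators obey weighted bounds that grow only logarithmically in time.

Section 3 contains the weak error estimate, Theorem 3.4. The method has features in common with that of Kovács, Lang and Petersson [KLP20], who treat finite element approximations of a stochastic wave equation and build on [W15, AKL16]. They write the weak error as a pairing, integrate by parts in the Malliavin sense, and control the nonlinearity through a negative norm, in which the error is smaller. Here the integration by parts is taken with respect to the invariant white noise. It leaves one Malliavin derivative on each factor of the pairing, and these derivatives are controlled by an energy identity that does not deteriorate with time.

Two ideas are borrowed. Comparing a non-solvable dynamics with a solvable one through their common Dirichlet form is the strategy of Quastel and Sarkar [QS23] for exclusion processes. It is related to the sector condition of [V95] and to the comparison in [QV07]. Writing a divergence-free drift through an antisymmetric matrix is classical, see [O87]. The new steps are an explicit formula for this matrix (Lemma 3.2) and its logarithmic bound (Theorem 3.1).

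Section 4 gives the applications. In the weakly asymmetric regime we obtain a convergence rate for the result of [GP16]. In the intermediate regime we show in Theorem 4.2 that the finite-dimensional distributions of the height are asymptotically those of (1.1), which yields the Baik–Rains law. The case of fixed $\beta$, and initial laws singular to the stationary one, are not treated.

Appendix A compares the KPZ equation on a large circle with the equation on the line.

We write $a\lesssim b$ if $a\le Cb$. Constants $C$ may change between lines. They may depend on $F$, on the symbol of $K$ in (1.2) and on moment exponents, but never on $\beta$, $L$, $t$ or the frequency cutoffs $N$, $M$ introduced below.

## 2. The growth model

Let $\mathbb T=\mathbb R/L\mathbb Z$, with wave numbers $k\in k_0\mathbb Z$, $k_0=2\pi/L$. We write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for the inner product and norm of $L^2(\mathbb T)$, and $\|\cdot\|$ for the operator norm. Put $\partial=\partial_x$ and $\Lambda=-\partial^2$. A *multiplier* is a Fourier multiplier with a real even symbol.

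Let $\mu$ be the law of white noise on $\mathbb T$ with zero spatial mean, and let $\mathbb E_\mu$ denote integration with respect to $\mu(dU)$. The letter $\zeta$ denotes a standard normal variable.

**Assumption 2.1.** The data of (1.2) satisfy the following conditions.

(i) The symbol $m\colon\mathbb R\to[-1,1]$ of $K$ is even and Riemann integrable, vanishes outside $[-1,1]$, and satisfies $|m(k)-1|\le C|k|$.

(ii) $F\in C^3(\mathbb R)$, and $|F'''(r)|\le C(1+|r|)^p$ for some $p\ge0$.

(iii) $0<\beta\le1$, $L\ge2\pi$ and $h(0,0)=0$. The slope $\partial h(0,\cdot)$ has law $\mu$ and is independent of $\xi$.

The averaged growth rate and its coefficients are
$$\sigma^2=L^{-1}\sum_{k\ne0}m(k)^2,\qquad j(r)=\mathbb EF(r+\sigma\zeta),\qquad c=\beta j'(0),\qquad\gamma=\tfrac12\beta j''(0).$$
We set $Q(r)=j'(0)r+\frac12j''(0)r^2$. Since $\sigma^2\le1/\pi$, the coefficients of $Q$ are bounded uniformly in $L$.

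We need a family of equations that contains the one for the slope $u=\partial h$. For $N\ge1$, a *model of order $N$* is an equation
$$\partial_tu=\partial^2u+\beta\,\partial KG(Ku)+\sqrt2\,\partial\xi,\qquad u(0)\sim\mu. \tag{2.1}$$
Here $K$ is any multiplier whose symbol takes values in $[-1,1]$ and vanishes outside $[-N,N]$. The flux is $G=Q$, and for $N=1$ we also allow $G=F$.

Fix $M\ge N$. Let $V$ be the space of real trigonometric polynomials with wave numbers $0<|k|\le M$, and let $\Pi$ be the orthogonal projection onto $V$. The modes outside $V$ are independent stationary Ornstein–Uhlenbeck processes. The projection $\Pi u$ is a nondegenerate diffusion on $V$ with generator
$$\mathcal L\phi=\mathcal L_0\phi+\langle b,D\phi\rangle,\qquad \mathcal L_0\phi=\operatorname{Tr}(\Lambda D^2\phi)-\langle\Lambda U,D\phi\rangle,\qquad b(U)=\beta\,\partial KG(KU).$$
The gradient $D$ on $V$ is the Malliavin derivative with respect to $\mu$. With $\nabla=\partial D$ we have $\mathbb E_\mu[\psi\mathcal L_0\phi]=-\mathbb E_\mu\langle\nabla\psi,\nabla\phi\rangle$ for compactly supported $\psi$.

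The drift satisfies $\langle b(U),U\rangle=0$, because $G(KU)\partial KU$ is a derivative. It also satisfies $\operatorname{div}b=0$, because $Db$ is the product of the antisymmetric operator $\partial$ and a symmetric one. Hence the diffusion does not explode and $\mu$ is invariant. The adjoint $P_t^*$ of its semigroup $P_t$ in $L^2(\mu)$ is the Markov semigroup generated by $\mathcal L^*=\mathcal L_0-\langle b,D\cdot\rangle$. For bounded continuous $f$, interior parabolic regularity shows that $P_tf$ is a classical solution of $\partial_t\phi=\mathcal L\phi$ for $t>0$.

Next we define the limit equation. Let $Z^*$ be the Itô solution on $\mathbb T$ of
$$\partial_tZ^*=\partial^2Z^*+\sqrt2\,\gamma Z^*\xi,\qquad Z^*(0)=e^{\gamma h(0)}.$$
Set $h^*=\gamma^{-1}\log Z^*$, the Cole–Hopf solution of the KPZ equation. If $\gamma=0$, let $h^*$ solve the linear equation instead. Put $u^*(t,x)=\partial h^*(t,x+ct)$.

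**Proposition 2.2** ([GP16, GP18]). *Fix $\beta$ and $L$, and let $u^N$ solve (2.1) with $G=Q$ and symbol $\mathbf 1_{[-N,N]}$. As $N\to\infty$, any finite family of Fourier coefficients of $u^N$ at finitely many times converges in law to the corresponding family for $u^*$. In particular, $u^*(t)$ has law $\mu$.*

For $c=0$, convergence to the stationary energy solution is proved in [GP16], and [GP18] identifies it with the Cole–Hopf solution. The general case follows by translating the modes $|k|\le N$ with velocity $c$.

Fix $t>0$ and let $f\colon V\to[-1,1]$ be continuous. Let $\phi_r=P_rf$ or $\phi_r=P_r^*f$ for a model of order $N$. We call
$$\nu(dU)=\int_0^t|\nabla\phi_r(U)|^2\,dr\;\mu(dU)$$
an *energy measure of order $N$*, and we write $\ell_N=\log(NL(1+t))$. The following lemma is the only regularity result that we need.

**Lemma 2.3.** *An energy measure $\nu$ of order $N$ has mass at most $1/2$. Let $B$ be a multiplier whose symbol vanishes outside $[-N,N]$, and suppose that $\mathbb E_\mu[(BU)(0)^2]\le\varsigma^2$ with $\varsigma>0$. Then, for every $q\ge0$,*
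$$\int\|BU\|_\infty^q\,d\nu\lesssim\varsigma^q\,\ell_N^{q/2}.$$

*Proof.* We treat $\phi_r=P_rf$. The other case differs only in the sign of $b$.

Let $\chi_R(U)=\chi(|U|/R)$, where $\chi$ is smooth, $[0,1]$-valued, equal to one on $[0,1]$ and zero on $[2,\infty)$. Then $\langle b,D\chi_R\rangle=0$. Moreover, $\nabla\chi_R$ and $\mathcal L_0\chi_R$ vanish for $|U|\le R$ and are bounded uniformly in $R\ge1$.

Let $w\ge0$ be a $C^2$ function with $w,|Dw|,\mathcal L^*w\in L^1(\mu)$. Integrate the identity $\partial_r\phi_r^2=\mathcal L\phi_r^2-2|\nabla\phi_r|^2$ against $\chi_Rw\,d\mu\,dr$, use $|\phi_r|\le1$, and let $R\to\infty$. This gives
$$2\int w\,d\nu\le\mathbb E_\mu w+t\,\mathbb E_\mu|\mathcal L^*w|. \tag{2.2}$$
The choice $w=1$ proves the first claim.

For the second claim, write $y(x)=(BU)(x)/\varsigma=\langle U,e_x\rangle$. Here $e_x\in V$ has wave numbers at most $N$, and $|e_x|\le1$. Take $w=\int_{\mathbb T}e^{y(x)^2/8}dx$. We compute
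$$\mathcal L^*e^{y(x)^2/8}=e^{y(x)^2/8}\Big[\Big(\frac14+\frac{y(x)^2}{16}\Big)|\partial e_x|^2-\frac{y(x)}4\langle\Lambda U+b(U),e_x\rangle\Big].$$
We have $|\partial e_x|\le N$ and $\mathbb E_\mu\langle\Lambda U,e_x\rangle^2\le N^4$. Since $(KU)(x)$ has variance at most $N/\pi$, also
$$\mathbb E_\mu\langle b(U),e_x\rangle^2\le N^2\,\mathbb E_\mu|G(KU)|^2\lesssim N^4L.$$
The variable $y(x)$ is centered Gaussian with variance at most one. So the Cauchy–Schwarz inequality and (2.2) yield $\int w\,d\nu\lesssim(1+t)N^2L^{3/2}$.

By Bernstein's inequality, $\|\partial y\|_\infty\le N\|y\|_\infty$. Hence $|y|\ge\|y\|_\infty/2$ on an interval of length $1/N$, and $w\ge N^{-1}e^{\|y\|_\infty^2/32}$. It follows that
$$\nu(\|y\|_\infty>z)\lesssim\min\big(1,e^{3\ell_N-z^2/32}\big).$$
Integrating this tail bound proves the lemma. ∎

## 3. Approximation and convergence

We now compare two models of order $N$ on the same space $V$. Objects belonging to the second model carry a tilde.

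### 3.1. Estimates in a negative norm

For $s\ge0$, define
$$K_s=Ke^{-s\Lambda},\qquad\sigma_s^2=\mathbb E_\mu[(K_sU)(0)^2],\qquad G_s(r)=\mathbb E\,G\big(r+(\sigma_0^2-\sigma_s^2)^{1/2}\zeta\big).$$
Let $S_s=S_s(U)$ be the symmetric operator on $V$ given by
$$S_sv=\Pi K_s\big(G_s'(K_sU)\,K_sv\big).$$
We measure the distance between the two models by
$$a_s(U)=\|\partial(S_s-\tilde S_s)\|.$$
Since $\|\partial K_s\|\lesssim s^{-1/2}$, the integral $\int_0^\infty a_s\,ds$ acts as a norm of order $-1$ of the difference of the linearized fluxes, defined through heat smoothing.

Put $\rho_s=(1+N^2s)^{-1/2}$ and $\varepsilon_s=e^{-sk_0^2/2}$. Let $i\in\{0,1\}$, and suppose that the symbol of a multiplier $B$ is bounded by $C(|k|/N)^ie^{-sk^2}\mathbf 1_{|k|\le N}$. Then
$$\|B\|\lesssim\rho_s^i,\qquad\|\partial B\|\lesssim N\rho_s^{i+1}\varepsilon_s,\qquad\mathbb E_\mu[(BU)(0)^2]\lesssim N\rho_s^{2i+1}. \tag{3.1}$$
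Indeed, $(k/N)^2\le\rho_s^2(1+sk^2)$ for $|k|\le N$, and
$$L^{-1}\sum_{0<|k|\le N}e^{-sk^2}\le\frac1{2\pi}\int_{-N}^Ne^{-sk^2}dk\lesssim N\rho_s.$$
We also record that
$$\int_0^\infty\rho_s^2\varepsilon_s\,ds\lesssim N^{-2}\ell_N,\qquad\int_0^\infty\rho_s^{5/2}\,ds=4N^{-2}. \tag{3.2}$$

**Theorem 3.1.** *Let Assumption 2.1 hold, and let $\nu$ be an energy measure of order $N$.*

(i) *Let $N=1$, let both models have the multiplier of (1.2), and let $G=F$, $\tilde G=Q$. Then*
$$\int a_s\,d\nu\lesssim\rho_s^2\varepsilon_s\,\ell_1^{1+p/2}.$$

(ii) *Let $G=\tilde G=Q$, and let the two symbols differ by at most $C|k|/N$. Then*
$$\int a_s\,d\nu\lesssim N\rho_s^2\varepsilon_s+N^{3/2}\rho_s^{5/2}\ell_N^{1/2}.$$

*The integrals of the right-hand sides over $s\in(0,\infty)$ are at most $C\ell_1^{2+p/2}$ and $CN^{-1/2}\ell_N$, respectively.*

*Proof.* Since $Q'$ is affine, $Q_s'=Q'$ for all $s$.

For (i), put $R_s=F_s'-Q'$. Here $\sigma_0=\sigma$, so the definition of $j$ gives
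$$\mathbb ER_s(\sigma_s\zeta)=\mathbb EF'(\sigma\zeta)-j'(0)=0,\qquad\mathbb ER_s'(\sigma_s\zeta)=\mathbb EF''(\sigma\zeta)-j''(0)=0.$$
Moreover, $|R_s''(r)|\lesssim(1+|r|)^p$. Applying the mean value theorem in $R_s'(r)=\mathbb E[R_s'(r)-R_s'(\sigma_s\zeta)]$ yields
$$|R_s'(r)|\lesssim(|r|+\sigma_s)(1+|r|)^p.$$
The same argument for $R_s$ then yields
$$|R_s(r)|\lesssim(|r|+\sigma_s)^2(1+|r|)^p.$$
By (3.1), $\sigma_s^2\lesssim\rho_s\le1$. Lemma 2.3 therefore gives
$$\int\|R_s(K_sU)\|_\infty\,d\nu\lesssim\rho_s\,\ell_1^{1+p/2}.$$
Since $a_s\le\|\partial K_s\|\,\|R_s(K_sU)\|_\infty$ and $\|\partial K_s\|\lesssim\rho_s\varepsilon_s$, claim (i) follows.

For (ii), put $B_s=K_s-\tilde K_s$. It satisfies (3.1) with $i=1$, while $K_s$ and $\tilde K_s$ satisfy (3.1) with $i=0$. Regarding functions as multiplication operators, we split
$$\partial(S_s-\tilde S_s)=\partial B_s\,Q'(K_sU)\,K_s+j''(0)\,\partial\tilde K_s\,(B_sU)\,K_s+\partial\tilde K_s\,Q'(\tilde K_sU)\,B_s=\mathrm I+\mathrm{II}+\mathrm{III}.$$
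Lemma 2.3 and (3.1) give
$$\int(\|\mathrm I\|+\|\mathrm{III}\|)\,d\nu\lesssim N\rho_s^2\varepsilon_s\big(1+(N\rho_s\ell_N)^{1/2}\big),\qquad\int\|\mathrm{II}\|\,d\nu\lesssim N\rho_s(N\rho_s^3\ell_N)^{1/2}.$$
This proves (ii). The last statement follows from (3.2). ∎

The cancellation of the constant and linear parts of $R_s$ is essential. A mismatch in the quadratic coefficient would replace $\rho_s^2$ by $\rho_s^{3/2}$ in (i), and the integral over $s$ would grow like $L^{1/2}$.

### 3.2. Weak convergence and Malliavin calculus

Choose an orthonormal basis of $V$, with coordinates $U_i$ and partial derivatives $D_i$, and put $\delta_i=D_i-U_i$. The Malliavin integration by parts formula reads
$$\mathbb E_\mu[\varphi\,\delta_i\eta]=-\mathbb E_\mu[\eta\,D_i\varphi] \tag{3.3}$$
for $C^1$ functions, one of which has compact support. We use it to express the drift through $S_s$.

**Lemma 3.2.** *For $\phi\in C^2(V)$ and compactly supported $\psi\in C^1(V)$,*
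$$\mathbb E_\mu[\psi\langle b,D\phi\rangle]=\beta\int_0^\infty\mathbb E_\mu\big\langle\nabla\phi,(\partial S_s+S_s\partial)\nabla\psi\big\rangle\,ds.$$

*Proof.* Let $\Gamma$ be a primitive of $G$, and put
$$\Theta_0(U)=\int_{\mathbb T}\Gamma(KU)\,dx,\qquad\Theta_s=e^{s\mathcal L_0}\Theta_0.$$
Mehler's formula gives
$$D\Theta_s=\Pi K_sG_s(K_sU),\qquad D^2\Theta_s=S_s.$$
Let $J$ be the antisymmetric matrix of $\partial$ on $V$, so that $\Lambda=-J^2$. Then $b=\beta JD\Theta_0$, and $D\Theta_s\to0$ locally uniformly as $s\to\infty$. Differentiating $\partial_s\Theta_s=\mathcal L_0\Theta_s$ with respect to $U$ gives
$$\partial_sD\Theta_s=\mathcal L_0D\Theta_s-\Lambda D\Theta_s. \tag{3.4}$$

The function $\Theta_s$ is invariant under translations of $U$, so $\langle JU,D\Theta_s\rangle=0$. Differentiating this identity gives
$$S_sJU=JD\Theta_s. \tag{3.5}$$

Consider the antisymmetric matrix
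$$A=JS_s\Lambda+\Lambda S_sJ=-J(JS_s+S_sJ)J.$$
Since $\mathcal L_0=\sum_{l,n}\Lambda_{ln}\delta_nD_l$, its first part satisfies
$$\sum_n\delta_n(JS_s\Lambda)_{in}=(J\mathcal L_0D\Theta_s)_i.$$
For the second part, the third derivatives of $\Theta_s$ cancel because $J$ is antisymmetric. By (3.5),
$$\sum_n\delta_n(\Lambda S_sJ)_{in}=-(\Lambda S_sJU)_i=-(J\Lambda D\Theta_s)_i.$$
Adding the two identities and using (3.4), we obtain $\sum_n\delta_nA_{in}=\partial_s(JD\Theta_s)_i$.

Now apply (3.3). The second derivatives of $\phi$ cancel because $A$ is antisymmetric, so
$$\frac d{ds}\mathbb E_\mu[\psi\langle JD\Theta_s,D\phi\rangle]=-\mathbb E_\mu\langle D\phi,AD\psi\rangle=-\mathbb E_\mu\big\langle\nabla\phi,(JS_s+S_sJ)\nabla\psi\big\rangle.$$
Integration over $s\in(0,\infty)$ completes the proof. ∎

The lemma leads to a bound on the weak error that involves only first Malliavin derivatives.

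**Proposition 3.3.** *Let $f,g\colon V\to[-1,1]$ be continuous, and let $\nu$ and $\tilde\nu$ be the energy measures of $P_rf$ and $\tilde P_r^*g$. Then*
$$\big|\mathbb E_\mu[g\,(P_tf-\tilde P_tf)]\big|\le2\beta\int_0^\infty\Big(\int a_s\,d\nu\Big)^{1/2}\Big(\int a_s\,d\tilde\nu\Big)^{1/2}ds.$$

*Proof.* Write $\phi=P_rf$ and $\psi=\tilde P^*_{t-r}g$, and let $\chi_R$ be as in Lemma 2.3. The field $\tilde b$ is divergence-free with respect to $\mu$, and $\langle\tilde b,D\chi_R\rangle=0$. Hence, for $0<r<t$,
$$\frac d{dr}\mathbb E_\mu[\chi_R\psi\phi]=\mathbb E_\mu[\chi_R\psi\langle b-\tilde b,D\phi\rangle]+\mathbb E_\mu\langle\nabla\chi_R,\phi\nabla\psi-\psi\nabla\phi\rangle.$$
Apply Lemma 3.2 to both drifts, with $\chi_R\psi$ in place of $\psi$. Since $S_s-\tilde S_s$ is symmetric, $\|(S_s-\tilde S_s)\partial\|=a_s$. The first term on the right is therefore at most
$$2\beta\int_0^\infty\mathbb E_\mu\big[a_s|\nabla\phi|\,(|\nabla\psi|+|\nabla\chi_R|)\big]\,ds$$
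in absolute value.

Integrate over $r\in(0,t)$ and let $R\to\infty$. The function $\int_0^\infty a_s\,ds$ has polynomial growth on $V$, and $\nu,\tilde\nu$ are finite. So all terms containing $\nabla\chi_R$ tend to zero by the Cauchy–Schwarz inequality. The left-hand side tends to
$$\mathbb E_\mu[gP_tf]-\mathbb E_\mu[f\tilde P_t^*g]=\mathbb E_\mu[g(P_tf-\tilde P_tf)].$$
For each $s$, the Cauchy–Schwarz inequality with respect to $a_s\,d\mu\,dr$ bounds the remaining term as claimed. ∎

We can now state the weak convergence result.

**Theorem 3.4 (Weak convergence).** *Let Assumption 2.1 hold and let $u=\partial h$ be the slope of the solution of (1.2). Let $0=t_0<t_1<\dots<t_n=t$, and let $f_0,\dots,f_n$ be measurable complex-valued functions with $|f_i|\le1$. Then*
$$\Big|\mathbb E\prod_{i=0}^nf_i(u(t_i))-\mathbb E\prod_{i=0}^nf_i(u^*(t_i))\Big|\le Cn\,\beta\,\big(\log(L(1+t))\big)^{2+p/2}.$$

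*Proof.* Both $u(t_i)$ and $u^*(t_i)$ have law $\mu$. By approximation in $L^1(\mu)$, we may assume that each $f_i$ is a continuous function of finitely many modes.

Consider two models of order $N$, and take $V$ large enough to contain these modes. With $\Delta_i=t_i-t_{i-1}$, the expectation for the first model equals
$$\mathbb E_\mu\big[f_0P_{\Delta_1}\big(f_1P_{\Delta_2}(\cdots P_{\Delta_n}f_n)\big)\big].$$
Replace $P$ by $\tilde P$ one factor at a time. The difference becomes a sum of $n$ terms of the form $\mathbb E_\mu[g(P_{\Delta_i}-\tilde P_{\Delta_i})f]$. The functions $f$ and $g$ are continuous and bounded by one, because the semigroups and their adjoints are Markov.

Split $f$ and $g$ into real and imaginary parts. Proposition 3.3 and Theorem 3.1 then bound the total difference by $Cn\beta\ell_1^{2+p/2}$ in case (i), and by $Cn\beta N^{-1/2}\ell_N$ in case (ii).

Denote a model by its symbol and flux, and follow the chain
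$$(m,F)\to(m,Q)\to(\mathbf 1_{[-1,1]},Q)\to(\mathbf 1_{[-2,2]},Q)\to(\mathbf 1_{[-4,4]},Q)\to\cdots.$$
The first step falls under case (i). The later steps fall under case (ii) with $N=1,2,4,\dots$, the first of them by Assumption 2.1(i). The errors sum to at most
$$Cn\beta\Big(\ell_1^{2+p/2}+\sum_{i\ge0}2^{-i/2}(\ell_1+i)\Big)\lesssim n\beta\,\ell_1^{2+p/2}.$$
By Proposition 2.2, the expectations along the chain converge to the one for $u^*$. ∎

## 4. Examples and universality

### 4.1. The weakly asymmetric case

Take $m=\mathbf 1_{[-1,1]}$, $\beta=\epsilon^{1/2}$ and $L=2\pi/\epsilon$, where $1/\epsilon$ is an integer. Then $\sigma^2=1/\pi$. The rescaled slope $u_\epsilon(T,X)=\epsilon^{-1/2}u(T/\epsilon^2,X/\epsilon)$ solves
$$\partial_Tu_\epsilon=\partial_X^2u_\epsilon+\epsilon^{-1}\partial_XK_\epsilon F(\epsilon^{1/2}K_\epsilon u_\epsilon)+\sqrt2\,\partial_X\xi$$
on a circle of length $2\pi$, where $K_\epsilon$ projects onto $|k|\le1/\epsilon$. Up to normalization, its low modes form the model of [GP16]. In the moving frame it converges to the stochastic Burgers equation with coefficient $j''(0)/2$.

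Theorem 3.4 bounds the weak error up to time $T$ by
$$Cn\,\epsilon^{1/2}\big(\log(2\pi(1+T)/\epsilon)\big)^{2+p/2}.$$
This tends to zero even for $T=\exp(\epsilon^{-\delta})$, provided that $\delta<1/(4+p)$. The factor $f_0$ allows any initial law with a bounded density with respect to $\mu$.

### 4.2. The intermediate case

Put $\sigma_\infty^2=\frac1{2\pi}\int m(k)^2\,dk$, and assume that
$$\mathbb EF''(\sigma_\infty\zeta)\ne0. \tag{4.1}$$
Since $\sigma\to\sigma_\infty$ as $L\to\infty$, $|\gamma|$ is then comparable to $\beta$ for large $L$. Examples are $F(r)=\sqrt{1+r^2}$, $F(r)=\cos r$ and $F(r)=r^2$, all with $p=0$, and $F(r)=r^4$ with $p=1$.

We consider sequences of parameters $(\beta,t,L)$ such that
$$\beta^4t\to\infty,\qquad L\ge t^5,\qquad\beta(\log L)^{2+p/2}\to0. \tag{4.2}$$
For $L=t^5$ this includes $\beta=t^{-\kappa}$ for every $\kappa\in(0,1/4)$, and $\beta=(\log t)^{-q}$ for every $q>2+p/2$. The exponent $5$ is chosen for convenience.

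Let $H=\log Z$, where $Z$ solves $\partial_TZ=\frac12\partial_X^2Z+Z\xi$ on $\mathbb R$. The initial height $H(0,\cdot)$ is a two-sided standard Brownian motion, independent of $\xi$. We use three known facts.

**Proposition 4.1.**

(i) *For each $T$, $H(T,\cdot)-H(T,0)$ is a two-sided standard Brownian motion* [BG97, FQ15].

(ii) *$\operatorname{Var}H(T,0)\le CT^{2/3}$ for large $T$* [BQS11].

(iii) *As $T\to\infty$, $(H(T,0)+T/24)/(T/2)^{1/3}$ converges in law to the Baik–Rains distribution $F_0$* [BCFV15], *which has mean zero* [BR00].

Set $T=2\gamma^4t$. For $\tau\in[0,1]$ and $y\in\mathbb R$, define
$$\mathfrak h(\tau,y)=\frac{h\big(\tau t,\;y|\gamma t|^{2/3}-c\tau t\big)-\beta j(0)\tau t}{(\gamma t)^{1/3}},\qquad \mathfrak H(\tau,y)=\frac{H\big(\tau T,\;y(T/2)^{2/3}\big)-\mathbb EH(\tau T,0)}{(T/2)^{1/3}}.$$
The cube root of $\gamma t$ is the real one, so it has the sign of $\gamma$.

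**Theorem 4.2 (Universality).** *Let Assumption 2.1 and (4.1) hold. Along any sequence satisfying (4.2), and for any fixed $\tau_i\in[0,1]$ and $y_i,\theta_i\in\mathbb R$, $i=1,\dots,n$,*
$$\mathbb E\exp\Big(\mathrm i\sum_i\theta_i\mathfrak h(\tau_i,y_i)\Big)-\mathbb E\exp\Big(\mathrm i\sum_i\theta_i\mathfrak H(\tau_i,y_i)\Big)\to0.$$
*In particular,*
$$\frac{h(t,-ct)-\beta j(0)t}{(\gamma t)^{1/3}}$$
*converges in law to the Baik–Rains distribution $F_0$.*

*Proof.* Theorem 3.4 concerns slopes, so we first express the height through the slope.

Along the sequence, $T\to\infty$ and $|\gamma t|\to\infty$. Eventually $t^{-1/2}\le\gamma^2\le1/2$, so that $T\le t$. Fix a smooth probability density $w_1$ supported in $[0,1]$, and put
$$W(X)=t^{-3}w_1(t^{-3}X),\qquad w(x)=\gamma^2W(\gamma^2x).$$
Then $w$ is supported in an interval of length at most $t^{7/2}<L$, and $|w|^2+|\partial w|^2\lesssim t^{-3}$.

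Let $h^c(r,x)=h(r,x-cr)$ and $u^c=\partial h^c$. Define
$$O(r,x)=h^c(r,x)-\langle h^c(r),w\rangle,\qquad O^*(r,x)=h^*(r,x)-\langle h^*(r),w\rangle.$$
The variable $O(r,x)$ is a measurable function of $u(r)$, and $O^*(r,x)$ is the same function of $u^*(r)$.

By (1.2), for $r\le t$,
$$\langle h^c(r)-h^c(0),w\rangle=\int_0^r\Big(-\langle u^c,\partial w+cw\rangle+\beta\langle F(Ku^c),Kw\rangle\Big)\,dr'+\mathcal N_r,$$
where $\mathcal N_r$ is centered Gaussian with variance $2r|w|^2$. The slope $u^c(r')$ has law $\mu$ and $m(0)=1$, so the right-hand side has mean $\beta j(0)r$. The Gaussian Poincaré inequality gives
$$\operatorname{Var}_\mu\langle F(KU),Kw\rangle\le\mathbb E_\mu\big|F'(KU)\,Kw\big|^2\lesssim|w|^2.$$
Hence the right-hand side has variance at most $Ct^2\cdot t^{-3}$. With $x_y=y|\gamma t|^{2/3}$, it follows that
$$\mathfrak h(\tau,y)-\frac{O(\tau t,x_y)-O(0,0)}{(\gamma t)^{1/3}}\to0\quad\text{in probability}.$$

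The joint characteristic function of the quotients on the left is the expectation of a product of functions of modulus one, each depending on $u$ at a single time. By Theorem 3.4 and (4.2), replacing $O$ by $O^*$ changes it by $o(1)$.

Finally, set $H^\circ(S,X)=\gamma h^*(S/(2\gamma^4),X/\gamma^2)$. This is the Cole–Hopf solution of (1.1) with period $\gamma^2L\ge t^{9/2}$, started from a standard Brownian bridge. We have
$$\frac{O^*(\tau t,x_y)-O^*(0,0)}{(\gamma t)^{1/3}}=\frac{H^\circ\big(\tau T,y(T/2)^{2/3}\big)-\int W(X)\big(H^\circ(\tau T,X)-H^\circ(0,X)\big)\,dX}{(T/2)^{1/3}}. \tag{4.3}$$
Proposition A.2 provides a coupling under which (4.3) differs from $\mathfrak H(\tau,y)$ by $o(1)$ in probability, for every $(\tau,y)$. This proves the first claim.

The variables in Proposition 4.1(iii) are tight and have bounded variances, so they are bounded in $L^2$. Their means therefore converge to the mean of $F_0$, which is zero. Thus $\mathfrak H(1,0)$ converges in law to $F_0$, and the second claim follows. ∎

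The first claim transfers every limit theorem for the finite-dimensional distributions of $\mathfrak H$ to the model (1.2). For convergence of the KPZ equation to the KPZ fixed point we refer to [QS23, V20, Wu23].

## Appendix A. The KPZ equation on a large circle

We first show that the solution on the line hardly depends on distant data.

Let $H=\log Z$ be as in Section 4.2. Let $H'=\log Z'$ be a second Cole–Hopf solution in the same filtration, of one of two kinds. It is either another copy of $H$, or a solution of period at least $2r$ started from a standard Brownian bridge with $H'(0,0)=0$. Suppose that its noise $\xi'$ agrees with $\xi$ on $[-r,r]$. Let $E$ be the event that the initial heights agree on $[-r,r]$.

**Lemma A.1.** *Let $S\to\infty$ and $r\ge S^2$. For any deterministic sets $\mathcal X\subset[-r/8,r/8]$ with at most $r$ points,*
$$\mathbf 1_E\max_{X\in\mathcal X}|H'(S,X)-H(S,X)|\to0\quad\text{in probability}.$$

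*Proof.* Let $p_s$ be the heat kernel of $\frac12\partial_X^2$ on $\mathbb R$. Its periodization, for any period at least one, is bounded by $C(1+s^{-1/2})$. The Itô isometry and the Cauchy–Schwarz inequality therefore give, for either kind of noise and predictable $f$,
$$\mathbb E\Big|\int_0^s\!\!\int p_{s-s'}(X-Y)f\,d\xi'\Big|^2\lesssim\int_0^s\big(1+(s-s')^{-1/2}\big)\int p_{s-s'}(X-Y)\,\mathbb Ef(s',Y)^2\,dY\,ds'. \tag{A.1}$$
We also use
$$\int p_s(X-Y)e^{a|Y|}\,dY\le2e^{a^2s/2+a|X|}. \tag{A.2}$$

Both initial values have second moments at most $e^{2|X|}$. Picard iteration in the mild equation, with (A.1) and (A.2), gives
$$\mathbb EZ(s,X)^2+\mathbb EZ'(s,X)^2\lesssim e^{Cs+2|X|}.$$

Subtract the two mild equations and multiply by $\mathbf 1_E$. Split the stochastic integrals into the parts $|Y|\le r$ and $|Y|>r$, and use $e^{2|Y|}\le e^{4|Y|-2r}$ on the latter. The quantity
$$d(s)=\sup_Xe^{-8s-4|X|}\,\mathbb E\big[\mathbf 1_E|Z-Z'|^2(s,X)\big]$$
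then satisfies
$$d(s)\lesssim e^{Cs-2r}+\int_0^s\big(1+(s-s')^{-1/2}\big)\,d(s')\,ds'.$$
The singular Gronwall lemma gives $d(S)\lesssim e^{CS-2r}$. Hence, for large $S$ and $|X|\le r/8$,
$$\mathbb E\big[\mathbf 1_E|Z-Z'|^2(S,X)\big]\le e^{-r}.$$
Outside an event of probability $re^{-r/2}$, it follows that $\mathbf 1_E|Z-Z'|(S,X)\le e^{-r/4}$ for all $X\in\mathcal X$.

By Proposition 4.1(i) and (iii), $\inf_{|X|\le r/8}Z(S,X)\ge e^{-r/8}$ with probability tending to one. So, on $E$, the ratio $Z'/Z$ tends to one uniformly on $\mathcal X$, in probability. ∎

**Proposition A.2.** *In the setting of the proof of Theorem 4.2, $H^\circ$ and $H$ can be coupled so that, for every $\tau\in[0,1]$ and $y\in\mathbb R$, the difference between (4.3) and $\mathfrak H(\tau,y)$ tends to zero in probability.*

*Proof.* Take $r=t^4$, and drive $H^\circ$ by the periodic extension of the restriction of $\xi$ to one period centered at the origin.

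On $[-r,r]$, the initial slope of $H^\circ$ differs in law from white noise only in one direction. The variance along the normalized constant function is $1-2r/(\gamma^2L)$, which tends to one. The two laws are therefore at total variation distance $o(1)$, and we can couple the initial heights so that $\mathbb P(E)\to1$. This settles the case $\tau=0$.

Let $\tau>0$ and $S=\tau T$. Apply Lemma A.1 to the point $y(T/2)^{2/3}$ and the integers in $[0,t^3]$. The spatial increments of $H(S,\cdot)$ and $H^\circ(S,\cdot)$ over distances at most one have variance at most one. Thus replacing $X$ by $\lfloor X\rfloor$ in these two functions changes their averages against $W$ by $O(1)$ in $L^1$. We may consequently replace $H^\circ$ by $H$ in (4.3), at a cost of $o(1)$ in probability.

It remains to show that $\int W(X)I(X)\,dX\to0$ in probability, where
$$I(X)=S^{-1/3}\big(H(S,X)-H(0,X)-\mathbb EH(S,0)\big).$$
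The field $I$ is stationary and centered, and it is bounded in $L^2$ by Proposition 4.1(ii). Let $I_z$ be its truncation to $[-z,z]$. Then $\mathbb E|I-I_z|\le C/z$.

Suppose that $|X-X'|>2t^2$. Recompute $I(X)$ after resampling the noise and the initial Brownian increments outside $[X-t^2,X+t^2]$. Do the same for $X'$, with an independent resampling. The two new variables are independent. By Lemma A.1 with $r=t^2$, they differ from $I(X)$ and $I(X')$ by $o(1)$ in probability, uniformly in $X$ and $X'$.

For fixed $z$, therefore, $\operatorname{Cov}(I_z(X),I_z(X'))\to0$ uniformly over such pairs. The remaining pairs have $W\otimes W$-measure $O(1/t)$. Hence $\int WI_z\,dX$ has variance $o(1)$, and
$$\limsup\,\mathbb E\Big|\int WI\,dX\Big|\le2C/z.$$
Letting $z\to\infty$ completes the proof. ∎
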